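\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\FD}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\foh}{\tfrac12}
\newcommand{\gep}{\epsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rek}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The First Moment for Quartic Fields]{The First Moment of Dedekind Zeta Functions of Quartic Fields}
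\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11R42 (primary), 11R16, 11M50, 11S90 (secondary).}
\keywords{Central values, quartic fields, Moments Conjecture, Shintani zeta functions}

\begin{abstract}
Assuming the Riemann Hypothesis for Dedekind zeta functions, we prove the conjectured asymptotic for the first moment of central values in the family of $S_4$-quartic fields: the sum of $\zeta_K(1/2)$ over fields of absolute discriminant at most $X$ is asymptotic to $-CX\log X$, with an explicit $C>0$. We also allow shifts of size $1/\log X$, and confirm both terms of the Conrey--Farmer--Keating--Rubinstein--Snaith recipe to leading order. We first average Dirichlet polynomials of any length $X^{\Theta}$ with $\Theta<1/2$, by combining the functional equation of the quartic Shintani zeta function with Poitou--Tate duality. This just misses the length of the approximate functional equation. A sharp upper bound for shifted moments and a normal families argument close the gap.
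\end{abstract}

\maketitle

\section{Introduction}

Little is known about the value of a Dedekind zeta function at the center of the critical strip. It can vanish, as Armitage \cite{Ar} showed using an Artin factor of root number $-1$. A conjecture of Serre predicts that root numbers are the only cause of vanishing, so that $\zeta_K(1/2)\neq0$ whenever $K$ has degree $n$ and Galois group $S_n$ (see the introduction of \cite{SST2}).

On average there are much more precise expectations. The $S_n$-fields, ordered by discriminant, should form a symplectic family in the sense of Katz and Sarnak \cite{KaSa,SST1}. Random matrix theory then predicts the size of the moments of the central values \cite{KeSn}, and the recipe of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} supplies the arithmetic constants. We call its output the Moments Conjecture.

For $n=2$ the first moment was found by Jutila \cite{Ju}. The case $n=3$ was taken up by Shankar, S\"odergren and Templier \cite{SST2}. They proved that infinitely many cubic fields have negative central value, and they obtained the smoothed first moment, for fields with a prescribed inert prime, under either the Lindel\"of Hypothesis or a positivity hypothesis. Ahlquist \cite{Ah} recently proved under GRH that $\zeta_K(1/2)\neq 0$ for at least $75\%$ of cubic fields.

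In this paper we treat $n=4$. Bhargava \cite{Bh2} counted these fields, and Shankar and Tsimerman \cite{ST} found a secondary term in the smoothed count. Their low lying zeros have been studied for test functions of small support \cite{Ya,CK,SST1}. The first moment requires Dirichlet polynomials of length $X^{1/2}$, where $X$ bounds the discriminant. For comparison, summing the error term in the counting theorem of \cite{EPW} allows length about $X^{1/24}$. We know of no earlier asymptotic for this moment, conditional or not.

\subsection{Notation}

For an \'etale $\Q$-algebra $K$ let $d_K$ be its absolute discriminant, and write
\begin{equation}
L(z,K)=\frac{\zeta_K(z)}{\zeta(z)}=\sum_{n\ge1}\frac{a_K(n)}{n^z}=\prod_pL_p(z,K),\qquad
\log L_p(z,K)=\sum_{j\ge1}\frac{t_K(p^j)}{jp^{jz}}.
\end{equation}
If $K$ has degree at most $4$, this is a product of Hecke $L$-functions of finite order, whose only possible pole is at $z=1$, of order $m\le3$. By GRH we mean the Riemann Hypothesis for Dedekind zeta functions. It implies the Riemann Hypothesis for these factors, and hence the Lindel\"of bound
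\begin{equation}\label{eq:lindelof}
\Big(\frac{z-1}{z+1}\Big)^mL(z,K)\ll_\gep\big(d_K(1+|z|)\big)^\gep\qquad(\Re z\ge\foh).
\end{equation}

For $r\in\{0,1,2\}$ let $\FD_r$ be the set of isomorphism classes of quartic fields with Galois group $S_4$ and $r$ complex places, and let $\FD$ be the union of these sets. Put $\Gamma_\R(z)=\pi^{-z/2}\Gamma(z/2)$ and $\gamma_r(z)=\Gamma_\R(z)^{3-r}\Gamma_\R(z+1)^r$. For $K\in\FD_r$ the functional equation says that
\begin{equation}\label{eq:Z}
Z_K(\alpha)=d_K^{\alpha/2}\,\frac{\gamma_r(\foh+\alpha)}{\gamma_r(\foh)}\,L(\foh+\alpha,K)
\end{equation}
is entire and even. Under GRH, $L(z,K)\ge0$ for $0<z<1$. Throughout, $\LL=\log X$ and $e(x)=e^{2\pi ix}$.

\subsection{Local weights}

Set $\kappa_0=1/48$, $\kappa_1=1/8$ and $\kappa_2=1/16$. We give an \'etale quartic $\Q_p$-algebra $K_p$ the weight
\begin{equation}
\mu_p(K_p)=\Big(1-\frac1p\Big)\frac{|d_{K_p}|_p}{|\Aut K_p|}.
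\end{equation}
A \emph{specification} $\Sigma$ consists of a signature $r$, a number $y\ge100$, and one \'etale quartic $\Q_p$-algebra for each $p\le y$. For $p\le y$ let $\Sigma_p$ be the set containing just that algebra, and for $p>y$ let $\Sigma_p$ contain all \'etale quartic $\Q_p$-algebras. Let $\FD_\Sigma$ be the set of $K\in\FD_r$ with $K\otimes\Q_p\in\Sigma_p$ for all $p$, and put
\begin{equation}
\Sg_\Sigma(z)=\kappa_r\prod_p(1-p^{-2z})\sum_{K_p\in\Sigma_p}\mu_p(K_p)L_p(z,K_p).
\end{equation}
The total weight at $p$ is $1+O(p^{-2})$, and the weighted sums of $a_K(p)$ and $a_K(p^2)$ are $O(1/p)$ and $1+O(1/p)$. Thus the product converges absolutely for $\Re z>1/3$, and is bounded for $\Re z\ge2/5$.

We call $\Sigma$ \emph{generic} if it prescribes one unramified prime with Frobenius a $4$-cycle and another with Frobenius a $3$-cycle. Every \'etale quartic algebra satisfying a generic specification is an $S_4$-field.

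For fixed $r$ and $y$, the numbers $\Sg_\Sigma(1/2)$ add up to $\kappa_r\Sg$, where
\begin{equation}
\Sg=\prod_p\Big(1-\frac1p\Big)\sum_{K_p}\mu_p(K_p)L_p(\foh,K_p)>0.
\end{equation}
With $u=p^{-1/2}$ and $h_k=\prod_{i=1}^k(1-u^i)^{-1}$, Serre's mass formula shows that the factor at $p$ is
\begin{equation}
(1-u^2)^2(1-u)\big(h_4+u^2h_1h_2+u^4h_2+u^4h_1^2+u^6h_1\big).
\end{equation}

\subsection{Main results}

\begin{thm}\label{thm:main}
Assume GRH. For each $r$, and uniformly for $a$ in compact subsets of $\C$,
\begin{equation}\label{eq:main}
\sum_{\substack{K\in\FD_r\\ d_K\le X}}L\Big(\frac12+\frac a{\log X},K\Big)=\Big(\kappa_r\Sg\,\frac{1-e^{-a}}{2a}+o(1)\Big)X\log X
\end{equation}
as $X\to\infty$. In particular
\begin{equation}
\sum_{\substack{K\in\FD\\ d_K\le X}}\zeta_K(\foh)\ \sim\ \frac5{48}\,\zeta(\foh)\,\Sg\,X\log X.
\end{equation}
\end{thm}

\begin{rek}
We may differentiate in $a$. Hence the sum of $L^{(k)}(1/2,K)$ over the fields in \eqref{eq:main} is asymptotic to $(-1)^k\kappa_r\Sg X(\log X)^{k+1}/(2k+2)$. The proof gives the leading term only; it does not reach the conjectured term of size $X$. We use GRH for Hecke $L$-functions of cubic fields, so the hypothesis for Dirichlet $L$-functions alone would not be enough for our argument.
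\end{rek}

The main input is the following estimate for shorter sums. We write $\widetilde W(s)=\int_0^\infty W(x)x^{s-1}dx$.

\begin{thm}\label{thm:limited}
Assume GRH. Let $\Sigma$ be generic, $W\in C_c^\infty(0,\infty)$ and $g\in C_c^\infty(0,1/2)$. There is a $\delta=\delta(g)>0$ such that
\begin{equation}\label{eq:limited}
\sum_{K\in\FD_\Sigma}W\Big(\frac{d_K}X\Big)\sum_n\frac{a_K(n)}{\sqrt n}\,g\Big(\frac{\log n}{\LL}\Big)
=\frac{\widetilde W(1)\Sg_\Sigma(\foh)}2\,X\LL\int g(u)\,du+O(X^{1-\delta}).
\end{equation}
\end{thm}

\begin{rek}
The exponent $1/2$ is a self-dual point. Our transformations relate the average of $a_K(n)$ over $d_K\approx X$ to a similar average over $d_K\approx n^4/X$, and they gain nothing at $n=X^{1/2}$. The second moment of quadratic twists of a modular form has a barrier of the same kind. Soundararajan and Young \cite{SY} passed it under GRH by means of upper bounds for shifted moments, and \S\ref{sec:extended} is a version of their idea.
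\end{rek}

In \S\ref{sec:conj} we work out what the Moments Conjecture predicts. In \S\ref{sec:dual} we express averages of coefficients through Shintani zeta functions and analyze the dual sums. In \S\ref{sec:nt} we prove Theorem \ref{thm:limited} and obtain the first moment for generic specifications. We remove the local conditions in \S\ref{sec:remove}, which proves Theorem \ref{thm:main}. The appendices contain the counting theorems we quote and the analytic estimates we need.

\section{Moments Conjecture}\label{sec:conj}

This section is heuristic and is not used in the proofs. For our family the recipe of \cite{CFKRS} has three steps.
\begin{enumerate}
\item Write $L(\foh+\alpha,K)$ as the two sums in its approximate functional equation. The root number is always $1$.
\item Replace each $a_K(n)$ by its limiting mean over the family, which is given by Lemma \ref{lem:bhargava}.
\item Complete both sums, and interpret them by analytic continuation.
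\end{enumerate}
For $\FD_\Sigma$ the outcome is that $\sum_{d_K\le X}L(\foh+\alpha,K)$ should be close to
\begin{equation}
\int_0^X\Big(\Sg_\Sigma(\foh+\alpha)\zeta(1+2\alpha)+x^{-\alpha}\frac{\gamma_r(\foh-\alpha)}{\gamma_r(\foh+\alpha)}\Sg_\Sigma(\foh-\alpha)\zeta(1-2\alpha)\Big)dx.
\end{equation}
At $\alpha=a/\LL$ the leading term is $\Sg_\Sigma(\foh)X\LL(1-e^{-a})/2a$. Summing over $\Sigma$ gives \eqref{eq:main}. The term $e^{-a}$ comes from the second sum in the approximate functional equation.

\section{Shintani zeta functions and the dual sum}\label{sec:dual}

\subsection{Pairs of conics}

Let $V$ be the space of pairs $v=(A,B)$ of ternary quadratic forms, which we identify with their Gram matrices. The group $G=(\GL_2\times\GL_3)/\{(t^{-2},t)\}$ acts on $V$, with $\GL_2$ changing the basis of the pencil and $\GL_3$ changing variables. Let $\Delta(v)$ be the discriminant of the binary cubic form $4\det(t_1A+t_2B)$. It has degree $12$, and $\Delta(gv)=\chi(g)\Delta(v)$, where $\chi(g)=(\det g_2)^6(\det g_3)^8$ is the determinant of $g$ on $V$. We use the following facts.

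\begin{enumerate}
\item[(a)] Over a field of characteristic $0$, the orbits with $\Delta\neq0$ correspond to \'etale quartic algebras. The algebra $K_v$ is the coordinate ring of the intersection of the two conics, and the stabilizer of $v$ is $\Aut K_v$. The cubic form defines the resolvent algebra of $K_v$. See \cite{WY}.

\item[(b)] Integral orbits correspond to quartic rings with a cubic resolvent ring \cite{Bh1}. Thus $|\Delta(v)|=\ind(v)^2d_{K_v}$, where $\ind(v)$ is the index of the ring in the maximal order. Whether $p\mid\ind(v)$ depends only on $v$ modulo $p^2$. If $p\nmid\ind(v)$, then so does $L_p(z,K_v)$.

\item[(c)] Given $K_p$, fix $v_0\in V(\Q_p)$ with this algebra. A \emph{model} of $K_p$ is a coset $G(\Z_p)g$ with $g\in G(\Q_p)$ and $gv_0\in V(\Z_p)$. We denote it by the vector $gv_0$. Exactly one model has index $1$. For $p\ge5$ the number of models of index $p^e$ is $O_\gep(p^{e(1/2+\gep)})$, uniformly in $p$ and $K_p$. For orders this bound is due to Nakagawa \cite{Na} (see also \cite[\S11]{ST}). It passes to models because a ring of content $c$ has the form $\Z+cO$, has index $c^3$ in the order $O$, and has $\sum_{d\mid c}d$ resolvents \cite{Bh1}.
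\end{enumerate}

Let $V_r\subset V(\R)$ be the open orbit of signature $r$. For a bounded $G(\Z)$-invariant function $\Phi$ on $V(\Z)$ put
\begin{equation}
\xi_r(s,\Phi)=\sum_{v\in G(\Z)\backslash (V(\Z)\cap V_r)}\frac{\Phi(v)}{|{\rm Stab}(v)|\,|\Delta(v)|^s}.
\end{equation}
This converges absolutely for $\Re s>1$ \cite{Yu,Bh2}. Suppose that $\Phi=\prod_p\Phi_p$, where $\Phi_p$ is a $G(\Z_p)$-invariant function on $V(\Z_p)$ and $\Phi_p=1$ for almost all $p$. Since $G$ has class number one,
\begin{equation}\label{eq:euler}
\xi_r(s,\Phi)=\sum_K\frac1{|\Aut K|}\prod_p\ \sum_{\text{models }v\text{ of }K\otimes\Q_p}\Phi_p(v)|\Delta(v)|_p^s,
\end{equation}
where $K$ runs over \'etale quartic algebras of signature $r$.

We use the pairing $[(A,B),(A',B')]={\rm tr}(AA'+BB')$. The lattice $V^*$ dual to $V(\Z)$ consists of pairs of integral symmetric matrices, so $V^*\subset V(\Z)$. If $\Phi$ has period $N$, put
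\begin{equation}
\widehat\Phi(w)=N^{-12}\sum_{v\bmod N}\Phi(v)e([v,w]/N)\quad(w\in V^*),
\end{equation}
and extend $\widehat\Phi$ by zero to $V(\Z)$. If $\Phi=\prod\Phi_p$ as above then $\widehat\Phi=\prod\widehat\Phi_p$, and each factor is $G(\Z_p)$-invariant. The units arising from the Chinese remainder theorem do not matter, since $G(\Z_p)$ contains the unit scalars.

For $p\ge5$ define
\begin{equation}
\lambda_p(v)=\#\{x\in\mathbb P^2(\F_p):A(x)=B(x)=0\}-1-p^{-1}-p^{-2}.
\end{equation}
Let $\RR_p$ be the set of nonzero pairs $(\alpha\ell^2,\beta\ell^2)\in V(\F_p)$ with $\ell$ a linear form. We use the same symbol for its preimage in $V(\Z_p)$. For squarefree $n$ put $\lambda_n=\prod_{p\mid n}\lambda_p$ and $1_{\RR_n}=\prod_{p\mid n}1_{\RR_p}$.

\begin{lem}\label{lem:lambda}
We have $\widehat\lambda_p=p^{-2}1_{\RR_p}$. For $v\in V(\Z)$ with $\Delta(v)\ne0$:
\begin{enumerate}
\item if $p\nmid\Delta(v)$ then $\lambda_p(v)=t_{K_v}(p)+O(1/p)$;
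\item if $p\nmid\ind(v)$ then $|\lambda_p(v)|\le3$;
\item if $p^e\,\|\,\ind(v)$ then $\lambda_p(v)\ll p^{1/2+e/4}$.
\end{enumerate}
\end{lem}

\begin{proof}
The number of common zeros is $p^{-2}\sum_x\sum_{\alpha,\beta}e((\alpha A(x)+\beta B(x))/p)$. The terms with $\alpha=\beta=0$ give $1+p^{-1}+p^{-2}$, and the others give $p^{-2}\sum_{w\in\RR_p}e([v,w]/p)$. This proves the first claim (compare \cite{TT}).

If $p\nmid\Delta(v)$ then the intersection is \'etale over $\Z_p$, which gives (1). By B\'ezout's theorem there are at most four common zeros, except in three cases.
\begin{itemize}
\item The forms have a common linear factor modulo $p$, say $x_3$. Then $p^{-1}v(x_1,x_2,px_3)$ is integral with discriminant $p^{-4}\Delta(v)$, so $e\ge2$.
\item They are dependent modulo $p$, say $p\mid B$. Then $(A,B/p)$ shows that $e\ge3$.
\item Both vanish modulo $p$. Then $e\ge6$.
\end{itemize}
There are $O(p)$ common zeros unless both forms vanish, and $O(p^2)$ if they do. This gives (2) and (3).
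\end{proof}

\subsection{Functional Equation}

Let $\Delta(\partial)$ be the constant coefficient operator attached to $\Delta$ by our pairing. On each $V_r$, the function $\Delta(\partial)|\Delta|^{s-1}$ is a nonzero constant times $b(s)|\Delta|^{s-2}$, where \cite{Ki}
\begin{equation}
b(s)=(s-1)^4\big(s-\tfrac56\big)^2\big(s-\tfrac76\big)^2\big(s-\tfrac34\big)^2\big(s-\tfrac54\big)^2.
\end{equation}
The next lemma is the functional equation of Sato and Shintani \cite{SS,Sa}. We recall the proof to exhibit the uniformity.

\begin{lem}\label{lem:fe}
Let $\Phi$ be $G(\Z)$-invariant of period $N$. Then $b(s)\xi_r(s,\Phi)$ is entire, and for an absolute constant $A_0$ it is $O(\|\Phi\|_\infty N^{24}(1+|s|)^{A_0})$ when $-1\le\Re s\le3$. For $-1<\Re s<0$,
\begin{equation}\label{eq:fe}
b(s)\xi_r(s,\Phi)=N^{12(1-s)}\sum_{j=0}^2\gamma_{rj}(s)\,\xi_j(1-s,\widehat\Phi),
\end{equation}
where the $\gamma_{rj}$ are holomorphic, independent of $\Phi$ and $N$, and $O((1+|s|)^{A_0})$.
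\end{lem}

\begin{proof}
For a Schwartz function $f$ and $\Re s>1$, unfolding gives
\begin{align}
\mathcal Z(f,\Phi,s)&:=\int_{G(\R)/G(\Z)}\chi(g)^s\sum_{\Delta(v)\ne0}\Phi(v)f(gv)\,dg\nonumber\\
&=\sum_jc_j\,\xi_j(s,\Phi)\int_{V_j}f\,|\Delta|^{s-1}dv\label{eq:unfold}
\end{align}
with constants $c_j>0$. Fix $f_1\in C_c^\infty(V_r)$ with nonzero integral, and take $f=\Delta(\partial)(|\Delta|^{2-s}f_1)$. This is holomorphic in $s$, and its Schwartz seminorms grow polynomially in vertical strips. Integrating by parts, we find that \eqref{eq:unfold} is a nonzero constant times $b(s)\xi_r(s,\Phi)$.

Both $f$ and its Fourier transform $\widehat f$ vanish where $\Delta=0$. Put $f^*(w)=\widehat f(w/N)$. By Poisson summation, the sum over $v$ equals
\[
\chi(g)^{-1}\sum_{\Delta(w)\ne0}\widehat\Phi(w)f^*({}^tg^{-1}w).
\]
Let $\mathcal Z^+$ be the part of the integral where $\chi(g)\ge1$. Then
\[
\mathcal Z(f,\Phi,s)=\mathcal Z^+(f,\Phi,s)+\mathcal Z^+(f^*,\widehat\Phi,1-s).
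\]
The right side is entire. For $-1\le\Re s\le3$ it is at most $\mathcal Z(|f|,|\Phi|,3)+\mathcal Z(|f^*|,|\widehat\Phi|,2)$ in absolute value, which gives the bound. For $\Re s<0$ the same Poisson formula shows that it equals $\mathcal Z(f^*,\widehat\Phi,1-s)$. Unfolding this gives \eqref{eq:fe}, with $\gamma_{rj}(s)$ a constant times $\int_{V_j}\widehat f\,|\Delta|^{-s}dw$.
\end{proof}

\subsection{Analyzing the dual sum}

By Lemma \ref{lem:lambda}, the dual sums are supported on the sets $\RR_p$. We first determine which algebras have a model there. For $\sigma'=\Re s'\ge1$ put
\begin{equation}
I_p(K_p)=\sum_{\text{models }w}|\Delta(w)|_p^{s'},\qquad
J_p(K_p)=\sum_{\text{models }w\in\RR_p}|p^{-8}\Delta(w)|_p^{s'}.
\end{equation}

\begin{lem}\label{lem:local}
Let $p\ge5$ and let $E_p$ be the resolvent algebra of $K_p$. Then
\begin{equation}\label{eq:local1}
I_p(K_p)\ll|d_{E_p}|_p^{\sigma'},\qquad J_p(K_p)\ll p^{1/2+\gep}|d_{E_p}|_p^{\sigma'}.
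\end{equation}
If $E_p$ is unramified, then
\begin{equation}\label{eq:local2}
I_p(K_p)=1_{K_p\ {\rm unramified}}+O(p^{-5/4}),\qquad J_p(K_p)=1_{K_p\ {\rm ramified}}+O(p^{-3/4}).
\end{equation}
\end{lem}

\begin{proof}
The discriminant of an integral cubic form with algebra $E_p$ is $d_{E_p}$ times the square of an element of $\Z_p$. Hence $\ord_pd_{K_p}=\ord_pd_{E_p}+2h$ with $h\ge0$. The claims about $I_p$ now follow from (c).

A model in $\RR_p$ has a representative
\begin{equation}\label{eq:normal}
w=(x_1^2+pA',\,pB')
\end{equation}
with $A',B'$ integral. Associate to it the model $w'=(x_1^2+pA',B')$, of index $p^e$ say. Then $\Delta(w)=p^6\Delta(w')$, so
\[
\ord_p(p^{-8}\Delta(w))=\ord_pd_{E_p}+2(e+h-1).
\]
Let $A_0',B_0'$ be the restrictions of $A',B'$ to $x_1=0$. The determinant of the pencil $w$ is $p^2$ times an integral cubic form congruent to
\begin{equation}\label{eq:cubicmodp}
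t_1\det(t_1A_0'+t_2B_0')\pmod p.
\end{equation}
In particular $e+h\ge1$.

The model $w$ is determined by $w'$ together with a member of its pencil modulo $p$ that is a double line. A pencil of two independent conics contains at most two double lines. So each $w'$ arises at most twice, unless its forms are dependent modulo $p$. In that case $e\ge3$ and it arises at most $p+1$ times. Divide $J_p$ by $|d_{E_p}|_p^{s'}$. By (c), the terms with $e+h=1$ contribute $O(p^{1/2+\gep})$, and the others contribute
\[
\ll p^{1+\gep-2}+\sum_{k\ge3}p^{1+k(1/2+\gep)-2(k-1)}\ll p^{-1+\gep}.
\]
This proves \eqref{eq:local1}. It remains to count the models $w$ for which $p^{-8}\Delta(w)$ is a unit, when $E_p$ is unramified.

By \eqref{eq:cubicmodp}, the unit condition says that, modulo $p$, the form $B_0'$ has distinct roots and $A_0'$ vanishes at neither. Take a common zero of the two forms over $\overline\Q_p$, scaled so that $\max|x_i|_p=1$. Then $|x_1|_p<1$, so $(x_2:x_3)$ reduces to a root of $B_0'$, and $A'(x)$ is a unit. Hence $|x_1|_p^2=|p|_p$ and $K_p$ is ramified. Therefore $h=1$ and $e=0$, and $w'$ is the unique model of index $1$. Since $B_0'$ has rank two modulo $p$, the only double line in its reduced pencil is $x_1^2$. Thus there is at most one such $w$, and there is none if $K_p$ is unramified.

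Conversely, suppose that $K_p$ is ramified and $E_p$ is not. Inertia is tame and lies in the Klein four-group, so it is generated by a double transposition. Its two orbits define an unramified quadratic subalgebra $F\subset K_p$, and $K_p=F(\sqrt{pu})$ for a unit $u$ of $F$. Write $O_F=\Z_p[\vartheta]$ and $u=u_0+u_1\vartheta$. Take
\[
B'=N_{F/\Q_p}(x_2-\vartheta x_3),\qquad A'=-u_0x_3^2-u_1x_2x_3.
\]
Then \eqref{eq:normal} has algebra $K_p$ and satisfies the unit condition.
\end{proof}

Thus the dual sum attached to $n$ essentially counts quartic algebras which ramify at the primes dividing $n$, while their resolvents do not. For a fixed resolvent this is an abelian counting problem, and a second Poisson summation turns it into coefficients of $L$-functions. Poisson summation in Galois cohomology is the basis of O'Dorney's treatment \cite{OD} of the Ohno--Nakagawa reflection theorems, and we use it in the same way.

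\begin{lem}\label{lem:dual}
Assume GRH. Let $6\mid q$, and let $\Psi=\prod_{p\mid q}\Psi_p$, where $\Psi_p$ is $G(\Z_p)$-invariant and $|\Psi_p|\le1$. For $\Re s'>1$ and $\Re z'>8\Re s'+1$ set
\begin{equation}
D_j^*(s',z';\Psi)=\sum_{(n,q)=1}\mu^2(n)\,n^{8s'-z'}\xi_j(s',\Psi1_{\RR_n}).
\end{equation}
Then $(z'-1)^3D_j^*$ extends holomorphically to $\Re s'>1$, $\Re z'>1/2$. It is $O_\eta(q(1+|z'|)^4)$ when $1+\eta\le\Re s'\le2$ and $\Re z'\ge1/2+\eta$.
\end{lem}

\begin{proof}
By \eqref{eq:euler}, $D_j^*=\sum_K|\Aut K|^{-1}\prod_\nu F_\nu(K\otimes\Q_\nu)$, where $\nu$ runs over the places of $\Q$. Here $F_\infty$ detects the signature $j$. For $p\mid q$ the factor $F_p$ is the sum defining $I_p$, weighted by $\Psi_p$. For $p\nmid q$ we have $F_p=I_p+p^{-z'}J_p$.

Write $S_4=M\rtimes S_3$ with $M=(\Z/2\Z)^2$. An \'etale cubic algebra $E$ gives a homomorphism from the Galois group of $\Q$ to $S_3$, and so makes $M$ a Galois module. Its lifts to $S_4$ are the cocycles with values in $M$. Let $K_\alpha$ be the quartic algebra defined by $\alpha\in H^1(\Q,M)$. Counting homomorphisms to $S_4$, we get
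\begin{equation}\label{eq:byE}
D_j^*=\sum_E\frac1{|\Aut E|\,|H^0(\Q,M)|}\sum_{\alpha\in H^1(\Q,M)}\prod_\nu F_\nu(\alpha).
\end{equation}

Fix $E$, and let $S$ consist of $\infty$ and the primes dividing $qd_E$. For finite $T\supset S$ let $H_T$ be the group of classes unramified outside $T$. It embeds in the group of elements of $E^\times/E^{\times2}$ with even valuations outside $T$. Hence
\begin{equation}\label{eq:HT}
|H_T|\le8^{|T|}\,|{\rm Cl}(E)[2]|.
\end{equation}
The module $M$ is self-dual. Define
\[
\widehat F_\nu(\beta)=|H^1(\Q_\nu,M)|^{-1/2}\sum_{\alpha\in H^1(\Q_\nu,M)}F_\nu(\alpha)\langle\alpha,\beta\rangle_\nu,
\]
where the local Tate pairing takes values in $\{\pm1\}$. By Poitou--Tate duality \cite[I.4.10]{Mi}, the image of $H_T$ in $\prod_{\nu\in T}H^1(\Q_\nu,M)$ is its own annihilator. Poisson summation on this finite group gives
\begin{equation}\label{eq:PT}
\sum_{\alpha\in H_T}\prod_{\nu\in T}F_\nu(\alpha)=\sum_{\beta\in H_T}\prod_{\nu\in T}\widehat F_\nu(\beta).
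\end{equation}

Let $p\notin S$. The unramified subgroup $U\subset H^1(\Q_p,M)$ is its own annihilator \cite[I.2.6]{Mi}, and $|U|=|H^0(\Q_p,M)|$. So $1_U$ is its own transform, and $1-1_U$ has transform $|U|1_{\{0\}}-1_U$. For $\beta\in U$, Frobenius has $|U|$ fixed points on the corresponding $M$-torsor if $\beta=0$, and none otherwise. The last transform is therefore $1_U(\beta)t_{K_\beta}(p)$. For $\Re z'\ge1/2$, Lemma \ref{lem:local} now yields
\begin{align}
F_p&=1_U+p^{-z'}(1-1_U)+O(p^{-5/4}),\nonumber\\
\widehat F_p(\beta)&=1_U(\beta)\big(1+t_{K_\beta}(p)p^{-z'}\big)+O(p^{-5/4}).\label{eq:Fhat}
\end{align}
In the initial range of $z'$ both functions are $1_U+O(p^{-5/4})$. By \eqref{eq:HT} and dominated convergence, we may let $T$ exhaust all places in \eqref{eq:PT}. We substitute the result into \eqref{eq:byE}.

Let $c$ be the product of the primes outside $S$ at which $\beta$ ramifies. By \eqref{eq:Fhat}, $\prod_{p\notin S}\widehat F_p(\beta)$ is $L(z',K_\beta)$ times an Euler product which converges absolutely for $\Re z'>1/2$. For $\Re z'\ge1/2+\eta$ that product is $O_{\eta,\gep}(c^{-5/4}(cqd_E)^\gep)$. The groups $H^1(\Q_\nu,M)$ have bounded order, so \eqref{eq:local1} gives
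\[
\prod_{\nu\in S}|\widehat F_\nu(\beta)|\ll_{\eta,\gep}(qd_E)^\gep d_E^{-\sigma'}.
\]
At $p=2,3$ we use here that there are finitely many local algebras, and that their sums converge because $\xi_r(s',1)$ does.

We have $d_{K_\beta}\ll(cqd_E)^3$. By \eqref{eq:lindelof} and \eqref{eq:HT}, the sum of the absolute values of all terms, multiplied by $|z'-1|^3$, is
\[
\ll(1+|z'|)^4q^\gep\sum_E|{\rm Cl}(E)[2]|\,d_E^{-\sigma'+\gep}\sum_cc^{-5/4+\gep}.
\]
The sum over $E$ converges for $\gep<\eta$. For cubic fields this follows from Lemma \ref{lem:twotorsion}, and for the other algebras from genus theory. This proves both the continuation and the bound.
\end{proof}

\section{First moment from Number Theory}\label{sec:nt}

In this section we assume GRH and fix a generic $\Sigma$, on which implied constants may depend. Genericity removes the reducible and imprimitive algebras, as an inert prime removes the reducible ones in \cite{SST2}.

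\subsection{Main Expansion}

For $\Re s>1$ and $\Re z>1/2$ the series
\begin{equation}
D(s,z)=\frac1{\zeta(2z)}\sum_{K\in\FD_\Sigma}\frac{L(z,K)}{d_K^s}
\end{equation}
converges absolutely, by \eqref{eq:lindelof}. We continue it by convexity, as is usual for multiple Dirichlet series; see \cite{DGH}, and \cite{Ce} for the use of GRH.

\begin{lem}\label{lem:D}
Let $\theta=10^{-3}$. The function $D(s,z)-\Sg_\Sigma(z)/(s-1)$ extends holomorphically to
\begin{equation}\label{eq:rect}
1-\theta<\Re s<2,\qquad\foh+2\theta<\Re z<3.
\end{equation}
It has polynomial growth there, locally uniformly in $(\Re s,\Re z)$.
\end{lem}

\begin{proof}
Let $V_\Sigma$ be the set of $v\in V(\Z)\cap V_r$ which, for each $p\le y$, have index prime to $p$ and the prescribed algebra at $p$. Each of these conditions defines one compact open $G(\Z_p)$-orbit. Together they have a period $q_0$, whose prime factors we take to be the primes $p\le y$. For $v\in V_\Sigma$ we have $K_v\in\FD_\Sigma$, and the stabilizer of $v$ is trivial. Put
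\begin{align}
P_v(z)&=\prod_{p>y}\big(1+\lambda_p(v)p^{-z}\big),\nonumber\\
C_v(z)&=\prod_{\substack{p>y\\ p\nmid\ind(v)}}\frac{L_p(z,K_v)(1-p^{-2z})}{1+\lambda_p(v)p^{-z}}=\sum_m\frac{c_v(m)}{m^z}.
\end{align}
By (b), $c_v(p^j)$ is an invariant function of $v$ modulo $p^2$. As a function of $p^{-z}$, each factor of $C_v$ is bounded by $4$ on the disc of radius $1/6$. Hence $|c_v(p^j)|\le4\cdot6^j$ and $|c_v(m)|\le m$.

Choose a smooth $\omega$, supported in $[1/2,2]$, with $\sum_Q\omega(m/Q)=1$ for $m\ge1$, where $Q=1,2,4,\dots$. Let $C_{v,Q}(z)=\sum_mc_v(m)\omega(m/Q)m^{-z}$. For squarefree $k$ with no prime factor up to $y$, set
\begin{equation}
D_{k,Q}(s,z)=\sum_{\substack{v\in G(\Z)\backslash V_\Sigma\\ k\mid\ind(v)}}\frac{P_v(z)C_{v,Q}(z)}{|\Delta(v)|^s}.
\end{equation}
Sieving for $\ind(v)=1$ gives
\begin{equation}\label{eq:sieve}
D(s,z)=\prod_{p\le y}L_p(z,\Sigma_p)(1-p^{-2z})\cdot\sum_k\mu(k)\sum_QD_{k,Q}(s,z).
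\end{equation}
Absolute convergence follows from the first of the three estimates below. Each is locally uniform in the real parts, and we always suppose $-1<\Re s<3$ and $\Re z<30$.

\emph{Region I: $\Re s>1$ and $\Re z>1/2$.} Let $E$ be the cubic resolvent field of $K=K_v$. The symmetric square of the standard representation of $S_4$ is the sum of the trivial, the standard and the two-dimensional representations. So for $p\nmid\Delta(v)$ and $\Re z\ge2/5$, the logarithm of the factor of $C_v$ at $p$ is
\[
\Big(\frac{t_K(p^2)+t_K(p)^2}2-1\Big)p^{-2z}+O(p^{-6/5})=\big(t_K(p)+t_E(p)\big)p^{-2z}+O(p^{-6/5}).
\]
Thus, in that half-plane, $C_v(z)$ is the entire function $L(2z,K)L(2z,E)$ times a holomorphic function which is $O(|\Delta(v)|^\gep)$. Mellin inversion, a shift to real part $2/5$, and \eqref{eq:lindelof} give
\[
C_{v,Q}(z)\ll Q^{-1/10}\big(|\Delta(v)|(1+|z|)\big)^\gep.
\]
Comparing $P_v(z)$ with $L(z,K)$ and using Lemma \ref{lem:lambda}, we likewise find that $P_v$ is holomorphic for $\Re z>1/2$, with
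\[
P_v(z)\ll\ind(v)^{1/4}\big(|\Delta(v)|(1+|z|)\big)^\gep.
\]
By (c), each $K$ has $O(j^{1/2+\gep})$ orbits of index $j$ in $V_\Sigma$. Therefore
\begin{equation}\label{eq:regionI}
D_{k,Q}(s,z)\ll\frac{1+|z|}{Q^{1/10}}\sum_Kd_K^{-\Re s+\gep}\sum_{k\mid j}j^{-5/4+\gep}\ll\frac{1+|z|}{k^{6/5}Q^{1/10}}.
\end{equation}

\emph{Region II: $\Re z>29$.} Expand $C_{v,Q}$, and for each $m$ expand the factors of $P_v$ at the primes dividing $km$. This writes $D_{k,Q}$ as a sum of $O(kQ^2)$ terms $\omega(m/Q)(md)^{-z}\,\Xi(s,z)$, indexed by $m$ and squarefree $d\mid km$. Here
\[
\Xi(s,z)=\sum_{(n,q)=1}\frac{\mu^2(n)}{n^z}\,\xi_r(s,\Phi\lambda_n),\qquad q=q_0(km)^2,
\]
and $\Phi(v)$ is $1_{k\mid\ind(v)}c_v(m)\lambda_d(v)$ times the indicator of the conditions at $p\le y$. The function $\Phi$ is a product of local invariant functions, has period $q$, and is bounded by $q^2$. Since $|\lambda_n|\le n^3$, Lemma \ref{lem:fe} shows that $b(s)\Xi$ is holomorphic in Region II and is $O(q^{26}(1+|s|)^{A_0})$.

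\emph{Region III: $\Re s<0$ and $\Re(z+4s)>5/2$.} On the overlap with Region II, equation \eqref{eq:fe} and Lemma \ref{lem:lambda} give
\[
b(s)\Xi(s,z)=q^{12(1-s)}\sum_j\gamma_{rj}(s)\,D_j^*(1-s,\,z+4s-2;\,\widehat\Phi).
\]
Lemma \ref{lem:dual}, applied after normalizing $\widehat\Phi$, continues $(z+4s-3)^3b(s)\Xi$ to Region III. It is bounded there by $q^{27}$ times a fixed polynomial in $|s|$ and $|z|$. Thus in Regions II and III, for an absolute constant $A_1$,
\begin{equation}\label{eq:regionIII}
(z+4s-3)^3b(s)D_{k,Q}(s,z)\ll(kQ)^{56}\,|(s+2)(z+2)|^{A_1}.
\end{equation}

Enlarge $A_1$ if necessary, divide the left side by $((s+2)(z+2))^{A_1}$, and apply Lemma \ref{lem:tube} to connected, relatively compact open subsets of the union of the three regions. Every pair of real parts in \eqref{eq:rect} has the form
\[
(1-\theta)\,\mathbf p+\theta\,(-\eta,\ \tfrac52+5\eta),
\]
with $\mathbf p$ in Region I and $\eta>0$ small. The second point lies in Region III. The factor $z+4s-3$ has real part greater than $1$ in \eqref{eq:rect}. So, by \eqref{eq:regionI} and \eqref{eq:regionIII}, $b(s)D_{k,Q}$ is holomorphic in \eqref{eq:rect} and is bounded by a fixed polynomial times
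\[
(k^{-6/5}Q^{-1/10})^{1-\theta}(kQ)^{56\theta}\le k^{-1.1}Q^{-0.04}.
\]
This is summable. By \eqref{eq:sieve}, $b(s)D(s,z)$ is holomorphic and of polynomial growth in \eqref{eq:rect}.

Since $D$ is holomorphic for $\Re s>1$, its only possible pole is along $s=1$. Suppose that $1<\Re z<3$. Then $L(z,K)/\zeta(2z)$ is the limit of its partial Euler products, uniformly in $K$. By Lemma \ref{lem:bhargava} its sum over $K\in\FD_\Sigma$ with $d_K\le X$ is $(\Sg_\Sigma(z)+o(1))X$. Hence $(s-1)D(s,z)\to\Sg_\Sigma(z)$ as $s\to1^+$, so the polar part of $D$ is $\Sg_\Sigma(z)/(s-1)$. The Laurent coefficients are holomorphic in $z$, so this holds throughout \eqref{eq:rect}. The maximum principle gives the growth bound near the zeros of $b$.
\end{proof}

\subsection{Limited support: Proof of Theorem \ref{thm:limited}}

Let $g$ be supported in $[\Theta_0,\Theta]\subset(0,1/2)$, and put $\check g(a)=\int g(u)e^{au}du$. By Fourier inversion and a contour shift, for every $c\ge0$,
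\begin{equation}\label{eq:inversion}
\sum_n\frac{a_K(n)}{\sqrt n}\,g\Big(\frac{\log n}\LL\Big)=\frac{\LL}{2\pi i}\int_{(c)}L(\foh+\alpha,K)\,\check g(\alpha\LL)\,d\alpha.
\end{equation}
Take $c=2\theta+\eta$ with $\eta>0$ small. The left side of \eqref{eq:limited} is then
\[
\frac{\LL}{(2\pi i)^2}\int_{(c)}\int_{(3/2)}D(s,\foh+\alpha)\,\zeta(1+2\alpha)\,\widetilde W(s)X^s\,\check g(\alpha\LL)\,ds\,d\alpha.
\]
On this line $\check g(\alpha\LL)\ll_AX^{\Theta c}(1+|\alpha|)^{-A}$ for every $A$. By Lemma \ref{lem:D} we may move the inner contour to $\Re s=1-\theta+\eta$. The new double integral is
\[
\ll\LL X^{1-\theta+\eta+\Theta(2\theta+\eta)}.
\]
Since $\Theta<1/2$, this saves a power of $X$ when $\eta$ is small. The pole at $s=1$ contributes
\[
\widetilde W(1)\,\frac{X\LL}{2\pi i}\int_{(c)}\Sg_\Sigma(\foh+\alpha)\,\zeta(1+2\alpha)\,\check g(\alpha\LL)\,d\alpha.
\]
Move this contour to $\Re\alpha=-1/10$. The pole at $\alpha=0$ gives the main term in \eqref{eq:limited}, and what remains is $O(\LL X^{1-\Theta_0/10})$. \qed

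\subsection{Extending the support}\label{sec:extended}

\begin{lem}\label{lem:smooth}
For $W\in C_c^\infty(0,\infty)$ and fixed real $a$,
\begin{equation}
\sum_{K\in\FD_\Sigma}W\Big(\frac{d_K}X\Big)L\Big(\frac12+\frac a\LL,K\Big)=\Big(\widetilde W(1)\Sg_\Sigma(\foh)\,\frac{1-e^{-a}}{2a}+o(1)\Big)X\LL.
\end{equation}
\end{lem}

\begin{proof}
Put $\kappa=\widetilde W(1)\Sg_\Sigma(\foh)$, and consider the even entire functions
\[
\MM_X(a)=\frac1{X\LL}\sum_{K\in\FD_\Sigma}W\Big(\frac{d_K}X\Big)Z_K\Big(\frac a\LL\Big).
\]
By Lemma \ref{lem:offline} and \eqref{eq:Z}, we have $\MM_X(a)\ll e^{|\Re a|/2}$ when $|a|\le\LL/4$ and $\Re a\ge0$. By evenness the same holds for $\Re a\le0$. Montel's theorem shows that every sequence $X\to\infty$ has a subsequence along which $\MM_X$ converges locally uniformly.

Let $\MM$ be such a limit. It is even, entire and of exponential type at most $1/2$. By Lemma \ref{lem:harper},
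\begin{equation}\label{eq:decay}
\MM(it)\ll(1+|t|)^{-3/4},
\end{equation}
so $\MM$ is square-integrable on the imaginary axis. The Paley--Wiener theorem gives an even function $\varphi\in L^2[-1/2,1/2]$ with
\[
\MM(a)=\int_{-1/2}^{1/2}\varphi(u)e^{au}du.
\]

For fixed $a\in\C$ and $d_K\asymp X$ we have $Z_K(a/\LL)=(e^{a/2}+O(1/\LL))L(\foh+a/\LL,K)$. By Lemma \ref{lem:offline}, along our subsequence,
\begin{equation}\label{eq:limitL}
\frac1{X\LL}\sum_{K\in\FD_\Sigma}W\Big(\frac{d_K}X\Big)L\Big(\frac12+\frac a\LL,K\Big)\longrightarrow e^{-a/2}\MM(a).
\end{equation}
For $a=it$ the left side is $O(1+|t|)$ uniformly in $X$. This follows from Lemma \ref{lem:harper} when $|t|\le X$, and from \eqref{eq:lindelof} otherwise.

Now let $g\in C_c^\infty(0,1/2)$, and use \eqref{eq:inversion} with $c=0$. By dominated convergence, the left side of \eqref{eq:limited}, divided by $X\LL$, tends to
\[
\frac1{2\pi}\int_{-\infty}^\infty e^{-it/2}\MM(it)\,\check g(it)\,dt=\int\varphi(u)\,g(\foh-u)\,du.
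\]
By Theorem \ref{thm:limited} this equals $\frac\kappa2\int g$. Hence $\varphi=\kappa/2$ almost everywhere on $(0,1/2)$, and by evenness on $(-1/2,1/2)$. Every subsequential limit is therefore $\MM(a)=\kappa\sinh(a/2)/a$. The lemma follows from \eqref{eq:limitL}.
\end{proof}

\begin{rek}
Theorem \ref{thm:limited} and the functional equation determine the Fourier transform of $\MM$ away from $u=0$, which corresponds to $n=X^{1/2+o(1)}$. They would still allow a point mass there. The decay \eqref{eq:decay} rules it out.
\end{rek}

\section{Removing the local conditions}\label{sec:remove}

\begin{proof}[Proof of Theorem \ref{thm:main}]
First let $a$ be real, so that all terms in \eqref{eq:main} are nonnegative for large $X$. Fields with $d_K\le\gep X$ contribute $O_a(\gep X\LL)$, by Lemma \ref{lem:offline}. Approximate the indicator of $[\gep,1]$ from above and below in Lemma \ref{lem:smooth}, and let $\gep\to0$. For every generic $\Sigma$ we obtain
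\begin{equation}\label{eq:sharp}
\sum_{\substack{K\in\FD_\Sigma\\ d_K\le X}}L\Big(\frac12+\frac a\LL,K\Big)=\Big(\Sg_\Sigma(\foh)\,\frac{1-e^{-a}}{2a}+o(1)\Big)X\LL.
\end{equation}

Given $j$, choose a set $\PP$ of $j$ primes exceeding $100$ with $\sum_{p\in\PP}p^{-1/2}\le1$, and let $y=\max\PP$. Let $\CC$ be the condition that one of the two unramified types, $4$-cycle and $3$-cycle, occurs at no prime of $\PP$. By Lemma \ref{lem:epw} its density $\delta(\CC)$ is at most $2(4/5)^j$.

The fields of $\FD_r$ which do not satisfy $\CC$ are partitioned by finitely many generic specifications, and we sum \eqref{eq:sharp} over these. The fields which satisfy $\CC$ contribute $O_a(\delta(\CC)X\LL)$ for large $X$, by Lemma \ref{lem:offline}. The constants $\Sg_\Sigma(\foh)$ of the omitted specifications add up to $O(\delta(\CC))$, because $\prod_{p\in\PP}L_p(\foh,K)$ lies between two positive absolute constants. Letting $X\to\infty$ and then $j\to\infty$ proves \eqref{eq:main} for real $a$.

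By Lemma \ref{lem:offline}, the left side of \eqref{eq:main}, divided by $X\LL$, is bounded on compact sets of $a$ as $X\to\infty$. Vitali's theorem extends the convergence to complex $a$. Finally, $\kappa_0+\kappa_1+\kappa_2=5/24$.
\end{proof}

\appendix

\section{Counting formulas}

\begin{lem}[\cite{Bh2}; \cite{Bh3}, Theorem 1.3]\label{lem:bhargava}
Let $\Sigma_p$ be sets of \'etale quartic $\Q_p$-algebras, containing all such algebras when $p$ is large. The number of $K\in\FD_r$ with $d_K\le X$ and $K\otimes\Q_p\in\Sigma_p$ for all $p$ is
\[
\Big(\kappa_r\prod_p\sum_{K_p\in\Sigma_p}\mu_p(K_p)+o(1)\Big)X.
\]
\end{lem}

The \emph{type} of a prime in a quartic field is either ``ramified'' or one of the five cycle types of Frobenius. Give a cycle type with $c$ elements in $S_4$ the probability $\frac c{24}(1+p^{-1}+2p^{-2}+p^{-3})^{-1}$, and give ``ramified'' the remaining probability. Take the types at distinct primes to be independent. We write $\delta(\CC)$ for the probability of a condition $\CC$ in this model, and $\E$ for expectation.

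\begin{lem}[\cite{EPW}]\label{lem:epw}
Let $\CC$ prescribe the type of each prime dividing a squarefree number $m$. The number of quartic fields with $d_K\le X$ which satisfy $\CC$ and do not have Galois group $D_4$ is
\[
c_4\,\delta(\CC)X+O_\gep(m^{1/2+\gep}X^{23/24+\gep}),
\]
where $c_4>0$ is absolute.
\end{lem}

\begin{lem}[\cite{Bh2}, Theorem 5]\label{lem:twotorsion}
The sum of $|{\rm Cl}(E)[2]|$ over cubic fields with $d_E\le X$ is $O(X)$.
\end{lem}

\section{Useful estimates}

\begin{lem}\label{lem:tube}
Let $\Omega\subset\R^2$ be open and connected, and let $F$ be holomorphic and bounded on $\Omega+i\R^2$. Then $F$ extends to a bounded holomorphic function on the tube over the convex hull of $\Omega$. The function $\mathbf p\mapsto\log\sup_{\mathbf t}|F(\mathbf p+i\mathbf t)|$ is convex on that hull.
\end{lem}

\begin{proof}
The extension exists by Bochner's theorem \cite[Theorem 2.5.10]{Ho}. If $|c|>\sup|F|$ then $1/(F-c)$ also extends, so the extension of $F$ omits $c$ and is bounded. Now apply the three lines theorem to $u\mapsto F(\mathbf p_1+u(\mathbf p_2-\mathbf p_1)+i\mathbf t)$.
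\end{proof}

In the next two lemmas $\PP$ is a finite, possibly empty, set of primes with $\sum_{p\in\PP}p^{-1/2}\le1$. We let $\CC$ be a condition on the types of the primes in $\PP$, and $\FD(X;\CC)$ the set of $K\in\FD$ with $d_K\le X$ which satisfy it. We suppose that $X$ is large in terms of $\PP$. The implied constants in the statements are absolute. The first proof adapts the method of Soundararajan \cite{So} and Harper \cite{Ha}.

\begin{lem}\label{lem:harper}
Assume GRH. For $|\tau|\le X$,
\begin{equation}
\sum_{K\in\FD(X;\CC)}|L(\foh+i\tau,K)|\ll\delta(\CC)X\LL\cdot
\begin{cases}(1+|\tau|\LL)^{-3/4}&\text{if }|\tau|\le1,\\ 1&\text{otherwise.}\end{cases}
\end{equation}
\end{lem}

\begin{proof}
For $10\le x\le X$ put $w_x(n)=n^{-1/\log x}\max(0,1-\log n/\log x)$. Soundararajan's inequality, in the form given by Chandee \cite[Theorem 2.1]{Ch}, states that
\[
\log|L(\foh+i\tau,K)|\le\sum_p\sum_{j\ge1}\frac{t_K(p^j)w_x(p^j)\cos(j\tau\log p)}{jp^{j/2}}+O\Big(\frac{\LL}{\log x}\Big).
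\]
For $p$ unramified in $K$ define
\[
Y_p(x)=\frac{t_K(p)w_x(p)\cos(\tau\log p)}{\sqrt p}+\frac{(t_K(p^2)-1)w_x(p^2)\cos(2\tau\log p)}{2p}.
\]
For ramified $p$ put $Y_p(x)=5/\sqrt p$, which majorizes the same expression. Then $Y_p(x)$ depends only on the type of $p$, and $|Y_p(x)|\le5/\sqrt p$. The terms with $j\ge3$ or $p\in\PP$ contribute $O(1)$. By Mertens' estimates there is an absolute $C_1$ such that
\begin{equation}\label{eq:sound}
\log|L(\foh+i\tau,K)|\le H+\sum_{p\le x,\ p\notin\PP}Y_p(x)+\frac{C_1\LL}{\log x},\qquad H=\sum_{p\le X}\frac{\cos(2\tau\log p)}{2p}.
\end{equation}
For the standard character $t$ of $S_4$, the means of $t(g)$, $t(g)^2$ and $t(g^2)$ are $0$, $1$ and $1$. Hence
\begin{equation}\label{eq:EY}
\E Y_p(x)\ll p^{-3/2},\qquad\E e^{Y_p(x)}\le\exp\Big(\frac{\cos^2(\tau\log p)}{2p}+\frac{C_2}{p^{3/2}}\Big)=:M_p.
\end{equation}

Let $\theta_0$ be a small absolute constant, and set
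\[
\theta_j=e^{-j}\theta_0,\quad X_j=X^{\theta_j},\quad\ell_j=\theta_j^{-3/4},\quad N_j=2\lceil5\ell_j\rceil,\quad m_j=\lfloor10^{-3}/\theta_j\rfloor.
\]
Let $J$ be the first index with $X_J\le\LL$. Divide the primes outside $\PP$ into blocks: $\mathcal I_j$ consists of those in $(X_{j+1},X_j]$ for $j<J$, and $\mathcal I_J$ of those up to $X_J$. For $0\le i\le j$ put $S_{j,i}=\sum_{p\in\mathcal I_j}Y_p(X_i)$. Call block $j$ \emph{good} for $K$ if $|S_{j,i}|\le\ell_j$ for all $i\le j$. Block $J$ is always good, since $|S_{J,i}|\le10\sqrt\LL$.

Let $T_j$ be the Taylor polynomial of $e^u$ of degree $N_j$. It is positive on $\R$ because $N_j$ is even, and $e^u\le(1+e^{-\ell_j})T_j(u)$ for $|u|\le\ell_j$. If every block is good, use \eqref{eq:sound} with $x=X_0$. Otherwise use $x=X_{j+1}$, where $j$ is the largest index of a block that is not good. In all cases
\begin{equation}\label{eq:majorant}
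\frac{|L(\foh+i\tau,K)|}{e^H}\ll\prod_{h=0}^JT_h(S_{h,0})+\sum_{j<J}e^{eC_1/\theta_j}\sum_{i\le j}\Big(\frac{S_{j,i}}{\ell_j}\Big)^{2m_j}\prod_{h=j+1}^JT_h(S_{h,j+1}).
\end{equation}

The right side is nonnegative, so we may sum it over all non-$D_4$ quartic fields satisfying $\CC$. Expand each product into monomials in the $Y_p$. If $\theta_0$ is small, then $2m_j\theta_j+\sum_hN_h\theta_h\le3/1000$. So each monomial involves primes whose product is at most $B=X^{3/1000}$, and these have at most $B^3$ combinations of types. The sup norms of the monomials, with their coefficients, add up to at most $BX^{o(1)}$. Here we use $J\ll\log\LL$ and $1/\theta_J\ll\LL/\log\LL$. By Lemma \ref{lem:epw}, the sum of the right side of \eqref{eq:majorant} is $c_4\delta(\CC)X$ times its expectation, with an error $O_\PP(B^5X^{23/24+\gep})=O_\PP(X^{0.98})$.

Let $\sigma_j=\sum_{p\in\mathcal I_j}1/p$. Then $\sigma_j\le2$ for $j<J$, and $\sigma_J\ll\log\log\LL$. Hoeffding's lemma and \eqref{eq:EY} give
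\[
\E e^{uS_{j,i}}\le\exp\big(13u^2\sigma_j+O(|u|)\big)\qquad(u\in\R).
\]
For small $\theta_0$ this has two consequences. First,
\[
\E T_j(S_{j,i})\le\E e^{S_{j,i}}+2^{-N_j}\E e^{2|S_{j,i}|}\le(1+e^{-\ell_j})\prod_{p\in\mathcal I_j}M_p.
\]
Second, for $j<J$,
\[
\E(S_{j,i}/\ell_j)^{2m_j}\le(C_3m_j/\ell_j^2)^{m_j}\le\theta_j^{m_j/4}.
\]
The blocks are independent, each $M_p\ge1$, and $\sum_j(j+1)e^{eC_1/\theta_j}\theta_j^{m_j/4}\ll1$. Hence the expectation of the right side of \eqref{eq:majorant} is $O(\prod_{p\le X}M_p)$. The sum in the lemma is therefore
\[
\ll\delta(\CC)X\exp\Big(\sum_{p\le X}\frac{1+3\cos(2\tau\log p)}{4p}\Big)+O_\PP(X^{0.99}).
\]
The exponential is always $O(\LL)$. For $|\tau|\le1$ we have
\[
\sum_{p\le X}\frac{\cos(2\tau\log p)}p=\log\frac{\LL}{1+|\tau|\LL}+O(1),
\]
which gives the stated decay.
\end{proof}

\begin{lem}\label{lem:offline}
Assume GRH. For complex $\alpha$ with $|\alpha|\le1/4$,
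\begin{equation}
\sum_{K\in\FD(X;\CC)}|L(\foh+\alpha,K)|\ll\delta(\CC)\,X^{1+\max(0,-\Re\alpha)}\LL.
\end{equation}
\end{lem}

\begin{proof}
Let $|c_K|\le1$, and consider $(1+\alpha)^{-1}\sum_Kc_KL(\foh+\alpha,K)$ on the strip $0\le\Re\alpha\le1$. There are $O(\delta(\CC)X)$ terms. On the left edge the function is $O(\delta(\CC)X\LL)$, by Lemma \ref{lem:harper} for $|\alpha|\le X$ and by \eqref{eq:lindelof} otherwise. On the right edge the same bound is trivial. By the Phragm\'en--Lindel\"of principle it holds throughout the strip. Choosing the phases $c_K$ proves the lemma for $\Re\alpha\ge0$, and the functional equation gives the case $\Re\alpha<0$.
\end{proof}

\end{document}
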